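\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\calL}{{\mathcal{L}}}
\newcommand{\calR}{{\mathcal{R}}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{On Finite Time Blow-up for the SQG Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the gradient of a compactly supported classical solution to the unforced inviscid SQG equation on the plane can blow up in finite time. Before the blow-up, this gradient has a modulus of continuity that is better than any power of the logarithm.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

The question addressed here is whether a classical solution to the surface quasi-geostrophic (SQG) equation can become singular in finite time. We allow neither a boundary nor an external force, and we require finite energy.

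The SQG equation describes the surface temperature of a rapidly rotating stratified fluid. It reads
\begin{equation}\label{1.1}
\theta_t+u\cdot\nabla\theta=0,\qquad u=\calR\theta:=\nabla^\perp(-\Delta)^{-1/2}\theta
\end{equation}
on $\bbR^2\times(0,T)$, where $\nabla^\perp=(-\partial_{x_2},\partial_{x_1})$, and we prescribe
\begin{equation}\label{1.2}
\theta(\cdot,0)=\theta_0.
\end{equation}

The blow-up problem for \eqref{1.1} goes back to Constantin, Majda, and Tabak \cite{CMT}, who pointed out its analogy with the one for the 3D Euler equations. C\'ordoba \cite{Cor} ruled out the closing of a simple hyperbolic saddle in finite time, and C\'ordoba and Fefferman \cite{CF} did the same for the semi-uniform collapse of two level sets along a curve of fixed length. In the opposite direction, Kiselev and Nazarov \cite{KN} obtained arbitrarily large finite growth of high Sobolev norms, and He and Kiselev \cite{HK} found solutions that either blow up or have exponentially growing second derivatives. Singularities are known for solutions of infinite energy \cite{CC}, as well as for less singular variants of \eqref{1.1} on the half-plane \cite{KRYZ,Zla2}, where the boundary is essential. In $C^k$ with $k\ge2$ and in $H^2$ the equation is ill-posed, and regularity can be lost instantly \cite{CM1,JK}. For the 3D Euler equations, blow-up was proved for $C^{1,\alpha}$ velocities by Elgindi \cite{Elg}; see \cite{CMZ} for a different construction and \cite{ABC,Zhe} for recent work. We are not aware of any previous example of blow-up for \eqref{1.1}, with finite energy and no force, in a class where it is locally well-posed.

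We provide such an example.

\begin{theorem}\label{T.1.1}
Let $\nu:=10^{-6}$. There are $T\in(0,1]$ and a compactly supported $\theta_0\in C^1(\bbR^2)$ such that \eqref{1.1}--\eqref{1.2} has a solution with compact support in $x$, with $\theta,u\in C([0,T);C^1_b(\bbR^2))$, and with the following properties. For each $\bar t<T$ there is $C<\infty$ such that
\begin{equation}\label{1.3}
|\nabla\theta(x,t)-\nabla\theta(x',t)|+|\nabla u(x,t)-\nabla u(x',t)|\le C\exp\left(-\big|\ln|x-x'|\big|^{\nu}\right)
\end{equation}
whenever $t\in[0,\bar t]$ and $0<|x-x'|<1$, while
\begin{equation}\label{1.4}
\lim_{t\to T}\|\nabla\theta(\cdot,t)\|_{L^\infty}=\infty\qquad\text{and}\qquad\int_0^T\|\nabla\theta(\cdot,t)\|_{L^\infty}dt=\infty.
\end{equation}
\end{theorem}

{\it Remarks.} 1. The solution is unique among classical solutions in $C([0,T);L^2)$ with bounded velocity, because any other such solution $\tilde\theta$ satisfies $\frac d{dt}\|\tilde\theta-\theta\|_{L^2}\le\|\nabla\theta\|_{L^\infty}\|\tilde\theta-\theta\|_{L^2}$.

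2. The modulus in \eqref{1.3} is $o(|\ln r|^{-p})$ as $r\to0$, for each $p$. In particular, $\theta_0\in L^2\cap B^1_{\infty,1}$. This space is preserved by $\calR$, and \eqref{1.1} is locally well-posed in it by the usual transport estimates \cite[Chapter 3]{BCD}.

3. We do not obtain $\theta_0\in C^{1,\alpha}$ for any $\alpha>0$, so the theorem does not settle the problem for such data or for smooth data.
\smallskip

Our starting point is an idea of Zlato\v s \cite{Zla}. A hyperbolic flow stretches a small region along a curve, incompressibility then makes the region thin, and so two level sets merge exponentially fast \emph{along a curve}. For the 2D Euler equations, considered in \cite{Zla}, the resulting straight filament generates only a bounded shear. For \eqref{1.1} the shear is inversely proportional to the width of the filament, so a thin enough filament evolves much faster than the flow that made it. We show that a slowly growing wave on it creates a new hyperbolic point on its center line, which can in turn produce the next filament. The lengths of the filaments tend to zero, so there is no conflict with \cite{CF}.

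A cascade of filament instabilities has long been proposed, on heuristic and numerical grounds, as a route to singularity for \eqref{1.1} \cite{HPGS,Juc,SD}. In that scenario each filament rolls up, whereas ours stay almost straight. This is possible because a wave with amplitude $\delta$ and growth rate $\sigma$ stretches the fluid at the center at rate $\sqrt\delta$ for a time of order $\sigma^{-1}$. The stretching is thus enormous when $\delta$ is slightly larger than $\sigma^2$, and such a wave can still be controlled by a convergent series. The general scheme of nested layers, each driven by the linearized flow of the earlier ones, is taken from the work of C\'ordoba, Mart\'inez-Zoroa, and Zheng \cite{CMZ,CM2}. We also use a contour equation like that in \cite{Rod}, detect instability by a neutral mode as in \cite{Lin}, and expand in powers of the growing mode as in \cite{Gre}.

Section \ref{S2} contains the analysis of a single periodic filament. We assemble the filaments and prove Theorem \ref{T.1.1} in Section \ref{S3}, and Section \ref{S4} explains what limits the regularity of $\theta_0$.

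\section{Some Estimates for a Periodic Filament}\label{S2}

Fix an even $f\in C^\infty(\bbR)$ with $f=1$ on $[0,1]$, $f'<0$ on $(1,2)$, and $f=0$ on $[2,\infty)$. Let $I:=[1,2]$ and $\mu:=|f'|$. The velocity generated by $f(x_2)$ is $(U(x_2),0)$, where
\[
U(y):=\frac1\pi\int_I\ln\left|\frac{y+y'}{y-y'}\right|\mu(y')dy'
\]
is smooth, positive on $I$, and satisfies $U'(0)>0$. Below, $\sigma>0$ is a small parameter, constants in $\lesssim$ and $O(\cdot)$ do not depend on it, and $o(1)$ refers to $\sigma\to0$.

We will see in Section \ref{S3} that a filament carried by a linear flow is described by
\begin{equation}\label{2.1}
\Theta_\tau+\kappa\,(\beta y-\Psi_y,\Psi_\alpha)\cdot\nabla\Theta=0,\qquad\Psi=(-\kappa^2\partial_\alpha^2-\partial_y^2)^{-1/2}\Theta,
\end{equation}
where $(\alpha,y)\in(\bbR/2\pi\bbZ)\times\bbR$ and $\kappa(\tau)>0$, $\beta(\tau)$ are given. We look for solutions that satisfy $\Theta(\alpha,y+\xi(\alpha,y,\tau),\tau)=f(y)$ for $y\in\pm I$, and that equal $1$ between these two bands and $0$ outside them. We always assume $\xi(-\alpha,-y)=-\xi(\alpha,y)$, which makes $\Theta$ even and is preserved by all the operations below. With $[F]:=F(\alpha,y)-F(\alpha-\kappa w,y-v)$, equation \eqref{2.1} becomes
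\[
\xi_\tau+\kappa\beta(y+\xi)\xi_\alpha=\frac\kappa{2\pi}\iint_{\bbR^2}\frac{f'(y-v)[\xi_\alpha]}{\sqrt{w^2+(v+[\xi])^2}}\,dv\,dw,
\]
with a principal value at $w=\pm\infty$. Let $r:=|(w,v)|$. When $|[\xi]|\le r/2$, expansion of the kernel in Legendre polynomials gives
\begin{equation}\label{2.2}
\xi_\tau=\calL\xi-\kappa\beta\xi\xi_\alpha+\sum_{l\ge1}T_l(\xi,\dots,\xi),
\end{equation}
where
\begin{align*}
\calL\xi&:=-\kappa\partial_\alpha\left((U+\beta y)\xi+(-\kappa^2\partial_\alpha^2-\partial_y^2)^{-1/2}(f'\xi)\right),\\
T_l(F_0,\dots,F_l)&:=\kappa\iint_{\bbR^2}M_l(w,v)f'(y-v)[\partial_\alpha F_0][F_1]\cdots[F_l]\,dv\,dw,\qquad|M_l|\le r^{-l-1}.
\end{align*}

Let $G_k$ be the function on $\bbR$ with Fourier transform $(k^2+\eta^2)^{-1/2}$, and define self-adjoint operators on $L^2(I,\mu\,dy)$ by
\[
K_k^\pm p(y):=\int_I\big(G_k(y-y')\pm G_k(y+y')\big)p(y')\mu(y')dy',\qquad H_k^\pm:=U-K_k^\pm.
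\]
If $\xi=p\cos j\alpha+q\sin j\alpha$ for $y\in I$ and $k:=j\kappa>0$, then $\xi_\tau=\calL\xi$ reads
\begin{equation}\label{2.3}
p_\tau=-k(H_k^-+\beta y)q,\qquad q_\tau=k(H_k^++\beta y)p.
\end{equation}

\begin{lemma}\label{L.2.1}
There is $k_c>0$ such that $H_k^-\gtrsim1$ for $k\ge k_c/2$ and $H_k^+\gtrsim\min\{k-k_c,1\}$ for $k\ge k_c$. For $k$ near $k_c$, the operator $W_k:=k^2(H_k^-)^{1/2}H_k^+(H_k^-)^{1/2}$ has a simple eigenvalue $e(k)$ with $e(k_c)=0<e'(k_c)$, and the rest of its spectrum is bounded below by a positive constant. The unit eigenvector $\chi_k$ can be chosen so that $\phi_k:=(H_k^-)^{1/2}\chi_k$ and $\phi_k^*:=(H_k^-)^{-1/2}\chi_k$ are smooth in $(k,y)$ and $\phi_{k_c}<0$ on $I$.
\end{lemma}

\begin{proof}
The function $\pi G_k(y)$ is the Macdonald function of order zero evaluated at $k|y|$. So $G_k>0$, and $-\pi yG_k'(y)$ decreases strictly from $1$ to $0$ as $k$ increases from $0$ to $\infty$. Hence $K_k^-$ has a positive kernel, and $K_k^-1$ is decreasing in $k$ and smaller than $U$ on $I$. Schur's test gives $H_k^-\ge\min_I(U-K_k^-1)>0$.

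The operators $K_k^\pm$ are compact. The Fourier transform shows that $\|K_k^\pm\|\lesssim k^{-1}$, that $\|\partial_kK_k^\pm\|\lesssim k^{-2}$, and that $\partial_kK_k^+$ is negative definite. Also $\langle K_k^+1,1\rangle\to\infty$ as $k\to0$. So the top eigenvalue of $U^{-1/2}K_k^+U^{-1/2}$ equals $1$ at a unique $k=k_c$. Since the kernel is positive, this eigenvalue is simple and its eigenfunction has a strict sign. Perturbation theory now gives the spectral claims, with $e'(k_c)=-k_c^2\langle\partial_kK^+_{k_c}\phi_{k_c},\phi_{k_c}\rangle$. Finally,
\[
U\phi_k-k^{-2}e(k)\phi_k^*=K_k^+\phi_k\qquad\text{and}\qquad U\phi_k^*-\phi_k=K_k^-\phi_k^*,
\]
so smoothness follows because $K_k^\pm$ gain one derivative.
\end{proof}

Let $R>1$ be a constant that will be fixed in the next proof. We call $\kappa\in C^1([0,\tau_2])$ and $\beta\in C([0,\tau_2])$ \emph{admissible} if there are $0\le\tau_0<\tau_-<\tau_1<\tau_2$ such that
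\begin{itemize}
\item[(a)] $\tau_0\le1$ and $\tau_2\le3\sigma^{-10}$, while $k_c/2\le\kappa\le e^{1/\sigma}$ and $|\beta|\le e^{1/\sigma}$ on $[0,\tau_2]$;
\item[(b)] $\kappa$ decreases on $[\tau_0,\tau_2]$ and $\int_{\tau_0}^{\tau_2}|\beta|d\tau\le\sigma^{-2}$;
\item[(c)] $e(\kappa)$ equals $\sigma^2$, $-\sigma^2$, $-R^2\sigma^2$ at $\tau_-,\tau_1,\tau_2$, respectively, and on $[\tau_-,\tau_2]$ we have $\frac12k_c\sigma^{10}\le-\kappa'\le5k_c\sigma^{10}$ and $|\beta|\le\sigma^8$.
\end{itemize}
So the wavenumber $\kappa$ slowly enters the unstable range and stops just inside it. We also call admissible the constant pair with $\beta=0$ and $e(\kappa)=-\sigma^2$, for which we let $\tau_1:=0$ and $\tau_2:=\sigma^{-10}$.

\begin{lemma}\label{L.2.2}
There are $R,C,c_*>0$ such that the following holds for all small $\sigma$ and all admissible $(\kappa,\beta)$. Equation \eqref{2.1} has even solutions $\Theta(\alpha,y,\tau;s)$ on $[0,\tau_2]$, with a parameter $s\in[0,\frac12]$, which equal $f(y)$ when $s=0$, equal $1$ for $|y|\le\frac12$, and vanish for $|y|\ge3$. They satisfy
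\begin{equation}\label{2.4}
\|\Theta\|_{C^{20}_{\alpha,y,s}}\le\sigma^{-C},\quad\|\Theta\|_{C^2_{\alpha,y}}\le\sigma^{-1}\ \text{ on }[0,\tau_2],\qquad\|\Theta-f\|_{C^{20}_{\alpha,y,s}}\le e^{-\sigma^{-6}}\ \text{ on }[0,\tau_1].
\end{equation}
For $s=\frac12$, let $(V_1,V_2)(\tau)$ be the image of $e_1$ under the linearization at the origin of the flow in \eqref{2.1}, and let $\Gamma:=(V_1^2+\kappa^2V_2^2)^{1/2}$. Then $|\Gamma-1|\le\sigma$ on $[0,\tau_1]$, we have $\Gamma(\tau)\le2\Gamma(\tau')$ whenever $\tau\le\tau'$, and
\begin{equation}\label{2.5}
(\ln\Gamma)'=(c_*+o(1))\sigma^{0.995}\qquad\text{on }[\tau_2-\sigma^{-0.999},\tau_2].
\end{equation}
\end{lemma}

\begin{proof}
We will solve \eqref{2.2} by a series $\xi=\sum_{n\ge1}s^n\xi_n$. For $F=\sum_jF_j(y)e^{ij\alpha}$ and $p=1,2$, let $\|F\|_p:=\sum_j\|F_j\|_{L^p(\mu\,dy)}$.

{\it Step 1: the linear equation in $L^2$.} The operator $\calL$ vanishes on the harmonic $j=0$. For $j\ge1$ and solutions of \eqref{2.3}, the terms with $\beta yU$ cancel in the derivative of the energy, and so
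\begin{equation}\label{2.6}
\left|\frac d{d\tau}\left(\langle H_k^+p,p\rangle+\langle H_k^-q,q\rangle\right)\right|\lesssim\left(\frac{|k'|}{k^2}+|\beta|\right)(\|p\|^2+\|q\|^2).
\end{equation}
By Lemma \ref{L.2.1} and (b), the norm of $(p,q)$ changes by a factor of at most $\exp(C\sigma^{-4})$ on $[\tau_0,\tau_-]$ when $j=1$, and on $[\tau_0,\tau_1]$ when $j\ge2$. On $[0,\tau_0]$ it changes by a bounded factor because $\|kK_k^\pm\|\lesssim1$.

When $j=1$ and $\tau\ge\tau_-$, let $P:=(H_\kappa^-)^{-1/2}p$ and $Q:=-\kappa(H_\kappa^-)^{1/2}q$. Then $P'=Q$ and $Q'=-W_\kappa P$, up to errors $O(\sigma^8)(\|P\|+\|Q\|)$. On $[\tau_-,\tau_1]$, which has length $O(\sigma^{-8})$, the positive quantity $\|Q\|^2+\langle(W_\kappa+2\sigma^2)P,P\rangle$ therefore has logarithmic derivative $O(\sigma)$. It follows that the propagator of $\calL$ between any two times in $[0,\tau_1]$ is bounded in $\|\cdot\|_2$ by
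\begin{equation}\label{2.7}
D:=\exp(C_0\sigma^{-7}),
\end{equation}
with $C_0\ge1$ independent of $R$.

On $[\tau_1,\tau_2]$ let $\lambda:=\sqrt{-e(\kappa)}\in[\sigma,R\sigma]$. Write $P=a\chi_\kappa+P^\perp$ and $Q=b\chi_\kappa+Q^\perp$, with $P^\perp,Q^\perp$ orthogonal to $\chi_\kappa$, and let
\[
w_\pm:=\tfrac12(a\pm b/\lambda),\qquad w_0:=\left(\|Q^\perp\|^2+\langle W_\kappa P^\perp,P^\perp\rangle\right)^{1/2}.
\]
Then $w_\pm'=\pm\lambda w_\pm$ and $w_0'=0$, up to errors $O(\sigma^7)(|w_+|+|w_-|+w_0)$. We have $b=-\kappa\langle q,\phi_\kappa\rangle$ with $\phi_\kappa$ bounded, so the factor $1/\lambda$ only affects the $L^1$ norm of a source term. Using \eqref{2.6} for $j\ge2$, we find that if $\xi_\tau=\calL\xi+N$ and $\xi(\tau_1)=0$, then
\begin{equation}\label{2.8}
\|\xi(\tau)\|_2\lesssim\int_{\tau_1}^\tau e^{1.1\int_{\tau'}^\tau\lambda}\left(\|N(\tau')\|_2+\sigma^{-1}\|\Pi N(\tau')\|_1\right)d\tau',
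\end{equation}
where $\Pi$ is the projection onto the harmonics $j=\pm1$.

Let $\xi_1$ be the solution of \eqref{2.3} with $j=1$ and with $w_-=w_0=0<w_+$ at time $\tau_1$. The cone $|w_-|+w_0\le\sigma^2w_+$ is forward invariant. Hence $m:=w_+$ satisfies
\begin{equation}\label{2.9}
m'=(1+o(1))\lambda m\qquad\text{and}\qquad\|\xi_1-m\phi_\kappa\cos\alpha\|_2\lesssim\sigma m\qquad\text{on }[\tau_1,\tau_2],
\end{equation}
with $\phi_\kappa$ extended oddly to $-I$. We normalize $\xi_1$ so that $m(\tau_2)=\delta:=\sigma^{1.99}$, and let $m_n:=\delta(m/\delta)^n$.

{\it Step 2: derivatives in $y$.} Until Step 5 we work on $[\tau_1,\tau_2]$. Let $\rho:=\sigma^{1.01}$, and for $F$ with harmonics $|j|\le n$ let
\[
|F|_n:=\sum_j\sum_{i=0}^{20}(\rho/n)^i\|\partial_y^iF_j\|_{L^\infty(\pm I)}.
\]
We have $\|kG_k\|_{L^2}\lesssim k^{1/2}$. Since $G_k'$ is odd and $|G_k'(y)|\le|y|^{-1}$, we also have
\[
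\|G_k'*\zeta\|_{L^\infty}\lesssim\ln(n/\rho)\|\zeta\|_{L^\infty}+(\rho/n)\|\zeta'\|_{L^\infty}
\]
for $\zeta$ supported in $[-2,2]$. So the nonlocal part of $\calL\xi$ has $|\cdot|_n$ norm at most
\[
C(\kappa n)^{1/2}\|\xi\|_2+C\kappa\rho\ln(n/\rho)|\xi|_n.
\]
The propagator of the local part from $\tau'$ to $\tau$ is multiplication by $\exp(-ij\int_{\tau'}^\tau\kappa(U+\beta y))$, whose norm is $O((1+\rho(\tau-\tau'))^{20})$. We now apply Duhamel's formula. Since $m_n'\ge0.9n\lambda m_n$ and $\rho\ln(n/\rho)=o(n\sigma)$ uniformly in $n$, solutions of $\xi_\tau=\calL\xi+N$ satisfy
\begin{equation}\label{2.10}
\sup_\tau\frac{|\xi|_n}{m_n}\lesssim\frac{|\xi(\tau_1)|_n}{m_n(\tau_1)}+\frac1{n\sigma}\sup_\tau\frac{n^{1/2}\|\xi\|_2+|N|_n}{m_n}.
\end{equation}
The function $\xi_1-m\phi_\kappa\cos\alpha$ solves such an equation with $|N|_1\lesssim\sigma m$, because $H_\kappa^+\phi_\kappa=-\lambda^2\kappa^{-2}\phi_\kappa^*$. At time $\tau_1$ it equals $-\lambda\kappa^{-1}m\phi_\kappa^*\sin\alpha$ on $I$. So \eqref{2.9} and \eqref{2.10} give $|\xi_1|_1\lesssim m$.

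{\it Step 3: the nonlinear terms.} Let $F_i$ have harmonics $|j|\le n_i$, where $n_0+\dots+n_l=n$, and let $n_a$ be the largest of the $n_i$. With $\epsilon:=0.01$, we claim that $T_l=T_l(F_0,\dots,F_l)$ satisfies
\begin{align}
\|T_l\|_2&\le C^ln\rho^{-(l-1+\epsilon)}\|F_a\|_2\prod_{i\ne a}n_i^2|F_i|_{n_i},\label{2.11}\\
|T_l|_n&\le C^ln\rho^{-(l-1+\epsilon)}|F_a|_{n_a}\prod_{i\ne a}n_i^2|F_i|_{n_i},\label{2.12}\\
\|T_1\|_1&\le Cn\|F_a\|_2\|F_i\|_2^{1-\epsilon}\left(n_i\rho^{-1}|F_i|_{n_i}\right)^\epsilon\qquad(i\ne a).\label{2.13}
\end{align}
It suffices to consider single harmonics and then sum. The derivative $\partial_\alpha$ costs at most $n$, and
\begin{equation}\label{2.14}
|[F_i]|\lesssim(n_ir/\rho)^\varsigma|F_i|_{n_i}\qquad\text{for each }\varsigma\in[0,1].
\end{equation}
We bound $|[F_a]|$ by $|F_a(y)|+|F_a(y-v)|$. We use \eqref{2.14} with $\varsigma=\epsilon$ for one of the other factors and with $\varsigma=1$ for the rest. The remaining kernel $r^{\epsilon-2}$ has integral $C|v|^{\epsilon-1}$ in $w$, which is integrable over $|v|\le4$. Schur's test then gives \eqref{2.11}. For \eqref{2.13} we apply \eqref{2.14} only to $|[F_i]|^\epsilon$, with $\varsigma=1$, and use H\"older's inequality.

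For \eqref{2.12} we differentiate in $y$ at fixed $(w,v)$ and argue as for \eqref{2.11}. This works unless all 20 derivatives fall on one $F_i$ with $i\ne a$, and in that case we exchange the roles of $F_i$ and $F_a$. The resulting extra factor is at most $n_a$. It is compensated by the ratio $(n_i/n)^{20}$ of the weights in the two norms, since $n_a(n_i/n)^{20}\le n_i$.

{\it Step 4: convergence on $[\tau_1,\tau_2]$.} For $n\ge2$ let $(\xi_n)_\tau=\calL\xi_n+N_n$ and $\xi_n(\tau_1)=0$, where $N_n$ is the coefficient of $s^n$ in the nonlinear part of \eqref{2.2}. The harmonics of $\xi_n$ and $N_n$ satisfy $|j|\le n$ and $j\equiv n$ mod $2$. Let
\[
X_n:=n^6\sup_\tau\frac{\|\xi_n\|_2}{m_n}\qquad\text{and}\qquad Z_n:=n^6\sup_\tau\frac{|\xi_n|_n}{m_n},
\]
so that $X_1,Z_1\lesssim1$. We claim that for $n\ge2$,
\begin{equation}\label{2.15}
Z_n\le\sigma^{-0.2},\qquad X_n\le\sigma^{0.95}\ \text{ if $n$ is even},\qquad X_n\le\sigma^{0.9}\ \text{ if $n$ is odd}.
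\end{equation}
Assume this for all indices from $2$ to $n-1$. We have $\prod_im_{n_i}=\delta^lm_n$ and $\delta\rho^{-\epsilon}\le\sigma^{1.97}$, as well as $\sum n_a^{-6}\prod_{i\ne a}n_i^{-4}\le C^ln^{-6}$, where the sum is over all $(n_0,\dots,n_l)$ with total $n$. The sums over $l$ converge because $\delta\rho^{-1}\sigma^{-0.2}=\sigma^{0.78}$. In units of $Cn^{-5}m_n$, estimate \eqref{2.12} therefore gives $|N_n|_n\le\sigma^{1.57}$, while \eqref{2.11} and \eqref{2.13} bound the parts of $N_n$ as follows:
\[
\begin{array}{l|c|c}
&\|\cdot\|_2&\|\cdot\|_1\\ \hline
l=1,\ n=2&\sigma^{1.97}&\sigma^{1.97}\\
l=1,\ n\ge3,\ \min\{n_0,n_1\}=1&\sigma^{1.97}X_{n-1}&\sigma^{1.97}X_{n-1}\\
l=1,\ \min\{n_0,n_1\}\ge2&\sigma^{2.67}&\sigma^{3.7}\\
l\ge2,\text{ and the term with }\beta&\sigma^{2.95}&\sigma^{2.95}
\end{array}
\]
Since $0.9n-1.1\ge n/3$, the integration in \eqref{2.8} contributes a factor $C(n\sigma)^{-1}$. If $n$ is even, then $\Pi N_n=0$ and we get $X_n\lesssim\sigma^{0.97}$. If $n$ is odd, then $n-1$ is even and we get $X_n\lesssim\sigma^{2.67-1}+\sigma^{2.92-2}\lesssim\sigma^{0.92}$. In both cases \eqref{2.10} gives $Z_n\lesssim\sigma^{-0.1}$. The constants do not depend on $n$, so \eqref{2.15} follows.

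For $s\le\frac12$ the series thus converges in $C^{20}_{\alpha,y,s}$, with norm at most $\sigma^{-C}$. Its sum satisfies $\|\xi\|_{C^1}\lesssim\sigma^{0.78}$ and $\|\xi\|_{C^2}\lesssim\sigma^{-0.23}$, and so it defines a solution $\Theta$ with the first two bounds in \eqref{2.4}. We also have
\begin{equation}\label{2.16}
\|\xi-sm\phi_\kappa\cos\alpha\|_2\lesssim\sigma^{0.9}m\qquad\text{and}\qquad\|\xi\|_{L^\infty}\lesssim\sigma^{-0.2}m.
\end{equation}

{\it Step 5: convergence on $[0,\tau_1]$.} If $\tau_1=0$, the last bound in \eqref{2.4} follows from \eqref{2.9}. Otherwise we solve the same equations for $\xi_n$ backward from $\tau_1$, and rough estimates suffice. Use $\rho:=D^{-1}$ in the definition of $|\cdot|_n$, and replace $m_n$ by $\tilde m^n$, where $\tilde m:=D^{2C_1}m(\tau_1)e^{1-\tau/\tau_1}$. By (a) and \eqref{2.7}, the argument in Step 2 gives
\[
|\xi_1|_1\le D^Cm(\tau_1)\qquad\text{and}\qquad\sup_\tau\frac{|\xi_n|_n}{\tilde m^n}\le\frac{D^C}n\sup_\tau\frac{|N_n|_n}{\tilde m^n}\quad(n\ge2).
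\]
Moreover, \eqref{2.12} holds with the additional factor $\kappa\le D$. If $C_1$ is large enough, independently of $R$, induction gives $|\xi_n|_n\le D^{-C_1}n^{-6}\tilde m^n$. From (c) and \eqref{2.9} we see that $m(\tau_1)\le\exp(-c(R^3-1)\sigma^{-7})$, with $c>0$ independent of $R$. We now fix $R$ so large that $D^{20}\tilde m\le D^{-1}$, and \eqref{2.4} follows.

{\it Step 6: the flow at the origin.} Let $s=\frac12$ and $\omega:=V_2/V_1$. With the derivatives of $\Psi$ evaluated at the origin,
\begin{equation}\label{2.17}
(\ln V_1)'=\kappa\big((\beta-\Psi_{yy})\omega-\Psi_{\alpha y}\big),\qquad\omega'=\kappa\big(\Psi_{\alpha\alpha}+2\Psi_{\alpha y}\omega-(\beta-\Psi_{yy})\omega^2\big).
\end{equation}
By (a) and \eqref{2.4}, we have $|V_1-1|+|\omega|\le e^{-3/\sigma}$ on $[0,\tau_1]$. The function $\Theta-f$ is supported away from the origin, so $\nabla^2\Psi(0)$ differs from its linearization in $\xi$ by $O(\|\xi\|_{L^\infty}^2)$. On $[\tau_1,\tau_2]$ we hence obtain from \eqref{2.16} that
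\[
\Psi_{\alpha\alpha}=(c_1+o(1))m,\qquad\Psi_{\alpha y}=O(\sigma^{0.9}m),\qquad\beta-\Psi_{yy}=U'(0)+o(1),
\]
where $c_1:=-\int_IG_{k_c}\phi_{k_c}\mu\,dy>0$. As $\int_{\tau_1}^{\tau_2}|\Psi_{\alpha y}|d\tau=o(1)$, the second equation in \eqref{2.17} gives $-2e^{-3/\sigma}\le\omega\lesssim\sqrt\delta$. The first one then shows that $V_1$ is non-decreasing up to a factor $1+o(1)$.

On $[\tau_2-2\sigma^{-0.999},\tau_2]$ we have $m=(1+o(1))\delta$, and $\sigma^{-0.999}\sqrt\delta\to\infty$. So $\omega=(1+o(1))\sqrt{c_1\delta/U'(0)}$ on the second half of this interval. This yields \eqref{2.5} with $c_*:=k_c\sqrt{c_1U'(0)}$, because $(\kappa^2\omega^2)'=O(\delta^{3/2})$ there.
\end{proof}

\section{Proof of Theorem \ref{T.1.1}}\label{S3}

We will use the standard fact (see \cite{CMT}) that \eqref{1.1} is locally well-posed in $H^{10}(\bbR^2)$, and that a solution persists as long as
\[
J(\theta,t):=\int_0^t\left(\|\nabla\theta\|_{L^\infty}+\|\nabla u\|_{L^\infty}\right)dt'
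\]
is finite, with $\|\theta(\cdot,t)\|_{H^{10}}\le\|\theta_0\|_{H^{10}}e^{CJ(\theta,t)}$.

All our solutions will satisfy $\theta(-x,t)=\theta(x,t)$, so that $u$ is odd and the origin is a stagnation point. Let $A'=\nabla u(0,t)A$ with $A(0)$ the identity, and let $\gamma(t):=|A(t)e_1|$. Incompressibility means that $\det A=1$, and so
\begin{equation}\label{3.1}
A=\Omega\begin{pmatrix}\gamma&d\\0&\gamma^{-1}\end{pmatrix}
\end{equation}
for some rotation $\Omega(t)$ and some $d(t)\in\bbR$. A small horizontal strip thus becomes thinner by the same factor by which it is stretched.

We say that $(\theta,T,\Lambda)$ is \emph{$\sigma$-good} if $\theta$ is an even compactly supported $H^{10}$ solution on $[0,T]$ with $T\le1$, and the following hold with $t_0:=T-30|\ln\sigma|/\Lambda\ge0$:
\begin{gather}
J(\theta,T)\le\sigma^{-1/2},\qquad\sup_{t\le T}\|\theta(\cdot,t)\|_{H^{10}}\le\exp(\sigma^{-1/2}),\qquad1\le\Lambda\le\sigma^{-1},\label{3.2}\\
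\Lambda/2\le(\ln\gamma)'\le2\Lambda\quad\text{and}\quad|\nabla u(0,\cdot)|\le\Lambda/\sigma\quad\text{on }[t_0,T],\label{3.3}\\
\gamma\le4\gamma(t_0)\quad\text{on }[0,t_0],\qquad\ln\gamma(T)\ge2\sigma^{-0.0001}.\label{3.4}
\end{gather}
We will show that if $\sigma$ is small, then adding one filament turns a $\sigma$-good triple into a $\sigma^{30}$-good triple $(\tilde\theta,\tilde T,\tilde\Lambda)$.

{\it Step 1: the new filament.} Let $t_c:=T-1/\Lambda$ and
\[
G:=\Lambda\sigma^{-10},\qquad g:=G/\gamma(t_c),\qquad\ell:=k_c\gamma(t_c)^2,\qquad h:=\exp(-\sigma^{-12}).
\]
The filament will have initial width of order $h$ and initial gradient of order $g$. By \eqref{3.2}--\eqref{3.4},
\begin{equation}\label{3.5}
g\le\exp(-\sigma^{-0.0001})=\exp\left(-|\ln h|^{1/120000}\right).
\end{equation}
Define
\[
\tau(t):=g\int_0^t\gamma,\qquad\kappa:=\frac\ell{\gamma^2},\qquad\beta:=\frac{\gamma d'-\gamma'd}{g\gamma},\qquad L:=\begin{pmatrix}\ell/\gamma&0\\0&\gamma\end{pmatrix}\Omega^{-1}.
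\]
By \eqref{3.1}, in the coordinates $(\alpha,y):=Lx$ the linear flow $x'=\nabla u(0,t)x$ becomes $\frac d{d\tau}(\alpha,y)=(\kappa\beta y,0)$. The number $\gamma d'-\gamma'd$ is the sum of the off-diagonal entries of $\Omega^{-1}\nabla u(0,t)\Omega$, so $|\beta|\le2|\nabla u(0,t)|/(g\gamma)$.

We have $\kappa(t_c)=k_c$ and $g\gamma(t_c)=G$. Let $\tilde T\in(t_c,T)$ be the time at which $e(\kappa)=-R^2\sigma^2$, and let $\tau_0:=\tau(t_0)$ and $\tau_2:=\tau(\tilde T)$. Then $(\kappa,\beta)$ is admissible as a function of $\tau$. Indeed, \eqref{3.3} and \eqref{3.4} give
\[
\tau_0\le4G\frac{\gamma(t_0)}{\gamma(t_c)}\lesssim\sigma^4,\qquad\tau_2\le\tau_0+\frac{2g\gamma(\tilde T)}\Lambda\le3\sigma^{-10},\qquad\int_{\tau_0}^{\tau_2}|\beta|d\tau\le\frac{60|\ln\sigma|}\sigma.
\]
They also show that $\kappa$ decreases on $[\tau_0,\tau_2]$ and is smallest at $\tau_2$. The upper bounds on $\kappa$ and $|\beta|$ in (a) follow from \eqref{3.2}. Property (c) follows from \eqref{3.3} and $\frac{d\kappa}{d\tau}=-2\kappa(\ln\gamma)'/(g\gamma)$, because $g\gamma=(1+o(1))G$ on $[\tau_-,\tau_2]$.

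Let $\Theta$ be from Lemma \ref{L.2.2}. Take even smooth $\chi_1,\chi_2:\bbR\to[0,1]$ supported in $[-2,2]$, with $\chi_1=1$ near $0$ and $\chi_2=1$ on the support of $\chi_1$, and let
\[
F(Y,\alpha,y,\tau):=\chi_2(Y)f(y)+\Theta\left(\alpha,y,\tau;\tfrac12\chi_1(Y)\right)-f(y).
\]
For each fixed $Y$, this is either one of the solutions $\Theta$ or a multiple of $f$, so it solves \eqref{2.1}. With $\eps:=h^{1/2}$ and $(\alpha,y)=L(t)x$, let
\[
\vartheta(x,t):=gF(\eps\alpha,\alpha,y,\tau(t)),
\]
and let $\tilde\theta$ be the solution to \eqref{1.1} with initial data $\theta(x,0)+h\vartheta(x/h,0)$.

{\it Step 2: the error.} Let $\theta_h(x,t):=h^{-1}\theta(hx,t)$, which solves \eqref{1.1} with velocity $u_h(x,t):=h^{-1}u(hx,t)$, and define $\tilde\theta_h$ in the same way. We claim that $\tilde\theta$ exists on $[0,\tilde T]$ and that $z:=\tilde\theta_h-\theta_h-\vartheta$ satisfies
\begin{equation}\label{3.6}
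\|z\|_{C^1}+\|\calR z\|_{C^1}\le h^{1/10}\qquad\text{on }[0,\tilde T].
\end{equation}
Below, $E$ denotes various quantities of the form $e^{C/\sigma}$. By \eqref{2.4} and \eqref{3.2}, these bound $g^{\pm1}$, $\|L^{\pm1}\|$, and $\|F\|_{C^{20}}$.

In the coordinates $(\alpha,y)$, the operator $\Omega^{-1}\calR$ is the Fourier multiplier
\[
S(k,\eta):=i(-\eta,\kappa k)(\kappa^2k^2+\eta^2)^{-1/2}.
\]
Let $u_*$ be obtained by applying $g\Omega S$ to $F$ with $Y$ held fixed and then setting $Y=\eps\alpha$. Write $F=\sum_jF_j(Y,y)e^{ij\alpha}$. The Fourier transform of $F_j(\eps\alpha,y)e^{ij\alpha}$ at $(j+\eps\zeta,\eta)$ is $\eps^{-1}\hat F_j(\zeta,\eta)$, and
\[
|S(j+\eps\zeta,\eta)-S(j,\eta)|\lesssim\left(\kappa\eps|\zeta|/|\eta|\right)^{1/2}.
\]
Since $|\eta|^{-1/2}\in L^{4/3}_{\rm loc}(\bbR)$, the Hausdorff--Young inequality gives
\begin{equation}\label{3.7}
\|\calR\vartheta-u_*\|_{W^{4,4}}\le E\eps^{-1+3/4+1/2}=Eh^{1/8}.
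\end{equation}

Let $\theta_a:=\theta_h+\vartheta$. Because $F$ solves \eqref{2.1} for each $Y$, the residual $\mathcal E:=\partial_t\theta_a+\calR\theta_a\cdot\nabla\theta_a$ equals
\[
\eps g\big(g\gamma\kappa\beta y+(Lu_*)_1\big)F_Y+(u_h-\nabla u(0,t)x)\cdot\nabla\vartheta+u_*\cdot\nabla\theta_h+(\calR\vartheta-u_*)\cdot\nabla\theta_a.
\]
The first two terms are supported where $|\alpha|\le2/\eps$ and $|y|\le3$. Together with two derivatives they are bounded by $E\eps$, since oddness of $u$ gives $|u_h-\nabla u(0,t)x|\le Eh^2|x|^3$. In the third term, $u_*$ vanishes for $|\alpha|>2/\eps$ and is bounded with its derivatives by $E(1+|y|)^{-1}$. Also, $|\nabla\theta_h|\le E\min\{1,h|x|\}$ because $\theta$ is even, and its higher derivatives are at most $Eh$. So these three terms have $W^{2,4}$ norms at most $E\eps^{3/4}$, and \eqref{3.7} yields $\|\mathcal E\|_{W^{2,4}}\le Eh^{1/8}$.

From \eqref{2.4} and \eqref{3.7} we also get
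\begin{equation}\label{3.8}
\|\nabla\vartheta\|_{L^\infty}+\|\nabla\calR\vartheta\|_{L^\infty}\lesssim\begin{cases}g\gamma&\tau\le\tau_1,\\ \sigma^{-1}g\gamma&\tau_1\le\tau\le\tau_2,\end{cases}
\end{equation}
so $J(\theta_a,\tilde T)\lesssim\sigma^{-11}$. The error satisfies $z(\cdot,0)=0$ and
\[
z_t+\calR(\theta_a+z)\cdot\nabla z=-\calR z\cdot\nabla\theta_a-\mathcal E.
\]
Choose $E_1=e^{C/\sigma}$ that bounds the second and third derivatives of $\theta_a$ and $\calR\theta_a$, and let $\mathcal N:=\sum_{i\le2}E_1^{-i}\|\nabla^iz\|_{L^4}$. Boundedness of $\calR$ on $L^4$ and the embedding $W^{2,4}\subseteq C^1$ give
\[
\mathcal N'\lesssim\left(1+\|\nabla\theta_a\|_{L^\infty}+\|\nabla\calR\theta_a\|_{L^\infty}\right)\mathcal N+E\mathcal N^2+Eh^{1/8}.
\]
Hence $\mathcal N\le\exp(C\sigma^{-11})h^{1/8}$ as long as $\tilde\theta$ exists and $t\le\tilde T$. By our choice of $h$, this proves \eqref{3.6} and existence up to time $\tilde T$. We also obtain
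\begin{equation}\label{3.9}
J(\tilde\theta,\tilde T)\lesssim\sigma^{-11}\qquad\text{and}\qquad\sup_{t\le\tilde T}\|\tilde\theta(\cdot,t)\|_{H^{10}}\le h^{-C}.
\end{equation}

{\it Step 3: the new hyperbolic point.} Let $\tilde u,\tilde\gamma$ correspond to $\tilde\theta$. By \eqref{3.6} and \eqref{3.7},
\[
\nabla\tilde u(0,t)=\nabla u(0,t)+\nabla u_*(0,t)+O(h^{1/10}).
\]
In the variables $(\alpha,y,\tau)$, the first two terms on the right generate the linearized flow from Lemma \ref{L.2.2}. So they carry $e_1$ to $\ell L^{-1}(V_1,V_2)$, which has length $\gamma\Gamma$. Gronwall's lemma and \eqref{3.9} now show that
\begin{equation}\label{3.10}
\|\ln\tilde\gamma-\ln(\gamma\Gamma)\|_{C^1([0,\tilde T])}\le h^{1/20}.
\end{equation}
Let $\tilde\Lambda:=c_*\sigma^{0.995}G$, so that $\sigma^{-9}\Lambda\le\tilde\Lambda\le\sigma^{-11}$. By \eqref{2.5}, \eqref{3.3}, and \eqref{3.10}, we have $(\ln\tilde\gamma)'=(1+o(1))\tilde\Lambda$ on an interval that ends at $\tilde T$ and has length $(c_*+o(1))\sigma^{-0.004}/\tilde\Lambda$. On this interval $|\nabla\tilde u(0,t)|\lesssim G/\sigma$. For each $t'$ in it and each $t\le t'$, we also have $\gamma(t)\le\gamma(t')$, and hence $\tilde\gamma(t)\le4\tilde\gamma(t')$ by Lemma \ref{L.2.2}. In particular, $\ln\tilde\gamma(\tilde T)\ge2\sigma^{-0.003}$. Together with \eqref{3.9}, these facts show that $(\tilde\theta,\tilde T,\tilde\Lambda)$ is $\sigma^{30}$-good.

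The same construction also starts the induction. For this we take $\theta=0$ (so $\gamma=1$), $\tilde T=1$, $g=G=\sigma^{-10}$, and $\ell$ with $e(\ell)=-\sigma^2$. Then $(\kappa,\beta)$ is the constant admissible pair, and Steps 2 and 3 again yield a $\sigma^{30}$-good triple.

{\it Step 4: the limit.} Fix a small $\sigma_0$ and let $\sigma_n:=\sigma_0^{30^n}$. We have obtained $\sigma_n$-good triples $(\theta^n,T_n,\Lambda_n)$ for all $n\ge1$, with $T_1=1$. Let $u^n,\gamma_n$ correspond to $\theta^n$, and let $G_n,g_n,h_n$ be the parameters used to pass from $\theta^n$ to $\theta^{n+1}$. Since $0\le T_n-T_{n+1}\le1/\Lambda_n$ and $\Lambda_{n+1}\ge\sigma_n^{-9}\Lambda_n$, the limit $T:=\lim T_n$ satisfies
\[
0<T_n-2/\Lambda_n\le T\le T_n.
\]
By \eqref{3.6}, we have $|\theta^{n+1}-\theta^n|\le h_n$ on $\bbR^2\times[0,T]$. The initial data are all supported in the unit disc, so the supports of $\theta^n$ have bounded measure. Hence $\theta^n$ converges uniformly and in $L^2$ to some $\theta$.

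Let $\bar t<T$. For all large $n$ we have $\bar t\le T_n-30|\ln\sigma_n|/\Lambda_n$. Then \eqref{3.10} and Lemma \ref{L.2.2} give $\gamma_{n+1}\le(1+2\sigma_n)\gamma_n$ on $[0,\bar t]$, so the $\gamma_n$ are uniformly bounded there. Let $w_n:=(\nabla\theta^{n+1}-\nabla\theta^n,\nabla u^{n+1}-\nabla u^n)$. From \eqref{3.5}, \eqref{3.6}, \eqref{3.8}, and \eqref{3.9} we obtain on $[0,\bar t]$ that
\[
\|w_n\|_{L^\infty}\le C_{\bar t}\exp\left(-|\ln h_n|^{1/120000}\right)\qquad\text{and}\qquad\|\nabla w_n\|_{L^\infty}\le h_n^{-C}.
\]
Thus $\theta^n$ and $u^n$ converge in $C([0,\bar t];C^1_b)$, and $\theta$ is a compactly supported classical solution on $[0,T)$. For $r=|x-x'|<1$, we estimate $|w_n(x,t)-w_n(x',t)|$ by the second bound when $r\le h_n^{2C}$ and by the first one otherwise. The sum over $n$ is then at most $C_{\bar t}(r^{1/4}+\exp(-c|\ln r|^{1/120000}))$, which proves \eqref{1.3}.

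Finally, let $t\in[T_n-3/\Lambda_n,T)$, so that $g_n\gamma_n(t)\gtrsim G_n$ by \eqref{3.3}. The filament added to $\theta^n$ equals $g_nh_n$ at the origin. It vanishes at the point $x_n$ that corresponds to $(\alpha,y)=(0,3)$, and $|x_n|=3h_n/\gamma_n(t)$. Since $\theta^n$ is even, its values at these two points differ by at most $h_n^{3/2}$. The error in \eqref{3.6} and all the later filaments contribute $O(h_n^{11/10})$. Both these quantities are $o(g_nh_n)$, so
\[
\|\nabla\theta(\cdot,t)\|_{L^\infty}\ge\frac{|\theta(0,t)-\theta(x_n,t)|}{|x_n|}\gtrsim G_n=\sigma_n^{-10}\Lambda_n.
\]
This holds on an interval of length at least $1/\Lambda_n$ that ends at $T$, and \eqref{1.4} follows. \qed

\section{Towards Smoother Initial Data}\label{S4}

The regularity of $\theta_0$ is determined by the relation \eqref{3.5} between the initial gradient $g$ and the initial width $h$ of a filament. To obtain $\theta_0\in C^{1,\alpha}$ one would need $g\lesssim h^\alpha$.

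How small $g$ can be depends on the stretching produced by the preceding filament, which is exponential in a small power of $\sigma^{-1}$. On the other hand, we had to take $h$ exponentially small in a large power of $\sigma^{-1}$. This is because in Step 2 of Section \ref{S3} we let errors grow, during the whole life of a filament, at a rate comparable to its shear.

We have not optimized the exponent $\nu$, but better bookkeeping alone is unlikely to give H\"older data. The wave that we use has wavenumber close to $k_c$ and grows slowly, while waves with wavenumber near $k_c/2$ grow at a rate of order one. Periodicity excludes the latter in Section \ref{S2}, but the cutoffs and the later filaments can excite them. A version of this construction for $C^{1,\alpha}$ or smooth data would have to suppress or cancel these waves, and we do not know how to do so.

\end{document}
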